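\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Boh}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}

\title[Mother bodies and planar orthogonal polynomials]{Mother bodies and planar orthogonal polynomials in the normal matrix model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the normal matrix model with a polynomial potential of any degree and a cut-off. For every domain $\Omega$ bounded by a regular polynomial curve we construct, by a mountain pass formula, a probability measure $\mu_*$ on a connected finite union of analytic arcs which has the same exterior potential as $\Omega$.

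Under an explicit inequality on the cut-off, we obtain strong asymptotics for the planar orthogonal polynomials everywhere off the support of $\mu_*$, and we show that $\mu_*$ is their limiting zero distribution.

For cubic potentials with complex coefficients, in the whole subcritical regime, such cut-offs exist and the support is a tree. For these cut-offs, this proves the asymptotic formula predicted by Bleher and Silva. For any degree and small area we prove Elbau's conjecture that the zeros accumulate on a tree. Finally, we show that the condition on the cut-off cannot be dropped, and that in high degree the zeros can accumulate on closed curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the normal matrix model with a compact cut-off $D\subset\C$, the joint density of the eigenvalues is proportional to
$$
\prod_{j<k}|\lambda_j-\lambda_k|^2\prod_{j=1}^n\chi_D(\lambda_j)e^{-n\mathcal V(\lambda_j)},
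$$
where
$$
\mathcal V(z)=\frac1{t_0}\big(|z|^2-2\re V(z)\big),\qquad V(z)=\sum_{k=1}^{d+1}\frac{t_k}{k}z^k,\quad t_{d+1}\neq0 .
$$
The cut-off is needed when $d\ge2$ and is due to Elbau and Felder \cite{EF}. They proved that for small $t_0$ the limiting eigenvalue distribution is $d\mu_0=(\pi t_0)^{-1}\chi_\Omega\,dA$, where $\Omega$ is bounded by a polynomial curve.

The correlation kernel is built from the monic \emph{planar orthogonal polynomials} $q_{j,n}$, which satisfy
\begin{equation}\label{orth}
\int_D q_{j,n}(z)\,\overline z^{\,k}e^{-n\mathcal V(z)}dA(z)=0,\qquad k=0,\dots,j-1 .
\end{equation}
Let $\mu_n$ be the normalized zero counting measure of $q_{n,n}$, and write $U^\nu(z)=-\int\log|z-s|\,d\nu(s)$. One expects $\mu_n$ to converge to a \emph{mother body} of $\Omega$, that is, a positive measure $\nu$ such that
\begin{enumerate}[label=(M\arabic*)]
\item $\supp\nu$ has zero area;
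\item $\C\setminus\supp\nu$ is connected;
\item $\supp\nu\subset\Omega$;
\item $U^\nu\ge U^{\mu_0}$ in $\C$, with equality in $\C\setminus\Omega$.
\end{enumerate}

Elbau \cite{E} identified the limit of $\mu_n$ assuming that the zeros are confined to a tree-like graph, and computed it in the Gaussian case and in the pure cubic case with small $t_0$. He conjectured that for every polynomial $V$ and small $t_0$ the zeros accumulate on a tree-like set in $\Omega$, with a distribution that has the exterior potential of $\mu_0$; see the account in \cite[Section~1]{BK}.

Later work replaced $q_{n,n}$ by multiple orthogonal polynomials $P_{n,n}$, obtained by discarding the terms that come from $\partial D$. These were analyzed for $V=z^3/3$ by Bleher and Kuijlaars \cite{BK} and for higher monomials by Kuijlaars and L\'opez-Garc\'ia \cite{KL}. Bleher and Silva \cite{BS} treated $V=z^3/3+t_1z$ with $0<t_1<1/4$. They constructed a mother body, found its transition from one cut to three cuts, and obtained the asymptotics of $P_{n,n}$ away from the transition. Their construction uses three inequalities which are checked numerically, and their results for $t_1<0$ are stated without proof. They predicted that the same asymptotic formula holds for $q_{n,n}$.

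For planar orthogonal polynomials with general confining potentials, strong asymptotics are known outside $\Omega$ and in a band of shrinking width inside it, by work of Hedenmalm and Wennman \cite{HW} and Hedenmalm \cite{H}. Asymptotics up to the mother body are known for special weights with point charges, which admit an exact Riemann--Hilbert problem; see for instance \cite{BBLM,KKL,LY}. Kieburg, Kuijlaars and Lahiry \cite{KKL} ask for a proof in greater generality.

In this paper we work with the polynomials $q_{n,n}$ themselves, in any degree. To each $z\in\Omega$ we attach a subharmonic function $L_z$ whose only local minimum is $z$, and we consider the level $B(z)$ at which the sublevel set around $z$ becomes unbounded. It turns out that $U^{\mu_0}+B/t_0$ is the potential of a measure $\mu_*$ on a finite graph. We then write $q_{n,n}(z)$, up to an exponentially small error, as a contour integral governed by $L_z$. In this way we prove the prediction of Bleher and Silva, for suitable cut-offs and all cubic potentials, and the conjecture of Elbau. We also show that the most optimistic statement, with every potential, every subcritical time and every cut-off, is false.

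Several ingredients have precedents. The Cauchy transform that we use, and its $\bar\partial$-equation, appear in \cite{IT,H}. Green's theorem is used to pass to contour integrals in \cite{BBLM,BS}, and our integral formula is akin to the Fourier--Laplace duality of the two-matrix model \cite{BEH}. Zero distributions are read off from a topologically selected saddle point by B{\o}gvad, H\"agg and Shapiro \cite{BHS} and by H\"agg and Shapiro \cite{HS}, for derivatives of powers of a polynomial. The function $B$ plays the role that the squared distance to the boundary has in Gustafsson's mother body of a convex polyhedron \cite{G}.

\section{Statement of main results}\label{sec:results}

We write $\D(z,\rho)$ for an open disc and $\D=\D(0,1)$. Gradients are regarded as complex numbers, and $\langle a,b\rangle=\re(\bar ab)$.

\subsection{Polynomial curves and cut-offs}

Let $d\ge1$, and suppose that
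$$
h(w)=rw+a_0+\frac{a_1}{w}+\dots+\frac{a_d}{w^d},\qquad r>0,\quad a_d\ne0,
$$
is injective in a neighborhood of $\{|w|\ge1\}$. Let $\Omega$ be the domain bounded by $h(\partial\D)$, and set $h^\#(w)=\overline{h(1/\bar w)}$. The Schwarz function $S=h^\#\circ h^{-1}$ is analytic near $\C\setminus\Omega$, equals $\bar z$ on $\partial\Omega$, and has an expansion
$$
S(z)=V'(z)+\frac{t_0}{z}+\Boh(z^{-2}),\qquad z\to\infty .
$$
This determines $V$ and $t_0$, and $\pi t_0$ is the area of $\Omega$. By the \emph{subcritical regime} we mean all triples $(\Omega,V,t_0)$ which arise in this way. We always work in this regime.

Let $H$ be a primitive of $h^\#h'$. It is the sum of $t_0\log w$ and a Laurent polynomial. We fix the constant of integration so that $2\re H=|h|^2$ on $\partial\D$ and
$$
g(z):=H(h^{-1}(z))=V(z)+t_0\log z+\ell+\Boh(z^{-1}),\qquad \ell\in\R .
$$
The function $\frac12|z|^2-\re g$ has Laplacian $2$ and vanishes together with its gradient on $\partial\Omega$. Hence, on both sides of the boundary,
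\begin{equation}\label{quad}
\tfrac12|z|^2-\re g(z)=\dist(z,\partial\Omega)^2(1+o(1)),\qquad z\to\partial\Omega .
\end{equation}
Put $u_0=\frac12|z|^2$ in $\Omega$ and $u_0=\re g$ elsewhere. This function has a locally Lipschitz gradient and $\Delta u_0=2\chi_\Omega$, so that
\begin{equation}\label{u0}
u_0=\re V-t_0U^{\mu_0}+\ell .
\end{equation}
Finally, set $R=\frac12|z|^2-u_0=\frac{t_0}2(\mathcal V+2U^{\mu_0})-\ell$.

A \emph{cut-off} is a compact set $D$ which contains $\overline\Omega$ in its interior and satisfies $R>0$ on $D\setminus\overline\Omega$. These are the variational conditions which make $\mu_0$ the equilibrium measure of $D$, as in \cite[Theorem~2.3]{BS}. By \eqref{quad}, cut-offs always exist.

\subsection{The mother body problem}\label{sec:mb}

For $z\in\Omega$ define
\begin{equation}\label{L}
L_z(s)=\tfrac12|s-z|^2-R(s)=u_0(s)-\langle z,s\rangle+\tfrac12|z|^2,\qquad s\in\C .
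\end{equation}
The gradient of $L_z$ is $s-z$ in $\overline\Omega$ and $\overline{S(s)}-z$ elsewhere. Its critical points are therefore the local minimum $z$, where $L_z=0$, and the \emph{saddles}
$$
s_j=h(1/\bar w_j)\notin\overline\Omega,\qquad j=1,\dots,d+1,
$$
where $w_j\in\D\setminus\{0\}$ are the solutions of $h(w)=z$. A saddle can be multiple only if $z$ is a \emph{branch point}, that is, one of the at most $d+1$ finite critical values of $h$.

Let $\cC_\lambda$ be the component of $\{L_z<\lambda\}$ which contains $z$, and set
\begin{equation}\label{B}
B(z)=\sup\{\lambda \mid \cC_\lambda\text{ is bounded}\}.
\end{equation}
We call $\cC(z)=\cC_{B(z)}$ the \emph{basin} of $z$, and the saddles on its boundary the \emph{passes} of $z$. We will see that there is always a pass. Define
$$
\Sigma_*=\{z\in\Omega \mid z\text{ has at least two passes, counted with multiplicity}\}.
$$
For $z\in\Omega\setminus\Sigma_*$ with pass $s_j$ put $\psi_1(z)=w_j$, and for $z\notin\Omega$ put $\psi_1(z)=h^{-1}(z)$. Let $\xi_1=h^\#\circ\psi_1$.

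\begin{thm}\label{thm:mb}
The set $\Sigma_*$ is a compact, connected, finite graph in $\Omega$. Its edges are analytic arcs and its free endpoints are branch points. The function $\psi_1$ is analytic in $\C\setminus\Sigma_*$, and
$$
d\mu_*(z)=\frac1{2\pi t_0}|\xi_{1+}(z)-\xi_{1-}(z)|\,|dz|
$$
is a probability measure with support $\Sigma_*$. It satisfies
$$
U^{\mu_*}=U^{\mu_0}\ \text{ in }\C\setminus\Omega,\qquad U^{\mu_*}-U^{\mu_0}=B/t_0>0\ \text{ in }\Omega .
$$
\end{thm}

Thus $\mu_*$ always satisfies (M1), (M3) and (M4), and it is a positive mother body measure in the sense of B{\o}gvad and Shapiro \cite{BoS}. It satisfies (M2) exactly when $\Sigma_*$ is a tree.

\subsection{The planar orthogonal polynomials}

Given a cut-off $D$, let $\Omega_D$ be the set of $z\in\Omega$ for which
\begin{equation}\label{wide}
B(z)<\tfrac12|\zeta-z|^2+R(\zeta)\qquad\text{for all }\zeta\in\partial D .
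\end{equation}
We say that $D$ is \emph{wide} if $\Omega_D=\Omega$.

\begin{thm}\label{thm:asy}
Let $D$ be any cut-off. The set $(\overline\C\setminus\Omega)\cup(\Omega_D\setminus\Sigma_*)$ is open, and uniformly on its compact subsets
\begin{equation}\label{asy}
q_{n,n}(z)=\sqrt{r\psi_1'(z)}\;e^{\frac n{t_0}\left(H(\psi_1(z))-V(z)-\ell\right)}\big(1+\Boh(n^{-1})\big).
\end{equation}
The square root is analytic on this set, does not depend on $n$, and equals $1$ at $\infty$.

If $D$ is wide, then \eqref{asy} holds on compact subsets of $\overline\C\setminus\Sigma_*$, all zeros of $q_{n,n}$ tend to $\Sigma_*$, and $\mu_n\to\mu_*$ weakly.
\end{thm}

\subsection{The cubic model}

After an affine change of variables, a cubic potential takes the form $V=z^3/3+t_1z$ with $t_1\in\C$.

\begin{thm}\label{thm:cubic}
Let $d=2$.
\begin{enumerate}[label=(\roman*)]
\item Wide cut-offs exist. More precisely, every cut-off containing
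$$
K=\overline\Omega\cup\bigcup_{z\in\Omega}\overline{\D\big(z,\sqrt{2B(z)}\big)}
$$
is wide, and every small compact neighborhood of $K$ is a cut-off.
\item $\Sigma_*$ is a single arc or a union of three arcs with a common endpoint. Hence $\mu_*$ satisfies {\rm(M1)--(M4)}.
\item For $V=z^3/3+t_1z$ and the parameters with $t_1>0$ considered in \cite{BS}, $\mu_*$ is the measure of \cite[Theorem~2.9]{BS}.
\end{enumerate}
\end{thm}

Consequently, for wide cut-offs, \cite[Theorems~2.14 and 2.15]{BS} hold with $q_{n,n}$ in place of $P_{n,n}$. In this form they extend to the transition curve, to negative $t_1$ and to non-real $t_1$. Only part (iii) uses results from \cite{BS}.

\subsection{Small time and Elbau's conjecture}

The hypotheses of the next theorem are those of Elbau and Felder.

\begin{thm}\label{thm:small}
Let $V=\sum_{j=k}^{d+1}t_jz^j/j$, where $k\ge2$, $t_k\ne0$ and $|t_2|<1$. Let $D$ be a compact neighborhood of $0$ such that $|z|^2-2\re V(z)>0$ on $D\setminus\{0\}$. Then for all sufficiently small $t_0$ the set $D$ is a wide cut-off and $\Sigma_*$ is a tree with $k$ free endpoints. In particular, the zeros of $q_{n,n}$ accumulate on this tree, and their limiting distribution is a mother body of $\Omega$.
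\end{thm}

\subsection{Two counterexamples}

One may hope that $\mu_n\to\mu_*$ for every cut-off, and that $\Sigma_*$ is always a tree. Both statements fail.

\begin{thm}\label{thm:sharp}
\begin{enumerate}[label=(\roman*)]
\item Let $D$ be a wide cut-off. Let $z\in\Omega$, and let $\zeta$ be an interior point of $D\setminus\overline\Omega$ with $[z,\zeta]\subset D$ and
$$
B(z)>\tfrac12|\zeta-z|^2+R(\zeta).
$$
Such pairs always exist. For every small $\varepsilon>0$, the measures $\mu_n$ of the cut-off $D\setminus\D(\zeta,\varepsilon)$ do not converge to $\mu_*$.
\item There is a polynomial curve which has a wide cut-off and for which $\C\setminus\Sigma_*$ is disconnected.
\end{enumerate}
\end{thm}

Two questions are left open for $d\ge3$ and general $t_0$. We do not decide whether a wide cut-off always exists. Nor do we decide whether, when $\Sigma_*$ is not a tree, some other measure satisfies (M1)--(M4).

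\subsection{Setup for the remainder of the paper}

Section~\ref{sec:land} studies basins and passes and proves Theorem~\ref{thm:mb}. The asymptotic analysis is in Section~\ref{sec:asy}. The cubic model is treated in Section~\ref{sec:cubic}, small times in Section~\ref{sec:small}, and the counterexamples in Section~\ref{sec:sharp}.

\section{Basins and passes. Proof of Theorem~\ref{thm:mb}}\label{sec:land}

\subsection{Landscapes}

We will also need scaling limits of $L_z$. A \emph{landscape} $L$ is a function of one of the following two kinds.
\begin{itemize}
\item $L=L_z$, possibly after a complex affine change of $s$ and an increasing affine change of the values. Its \emph{well} is the point corresponding to $z$.
\item $L=\log|s|+\re p(s)$, where $p$ is a polynomial of degree at least $2$. Its well is $0$.
\end{itemize}
A landscape is subharmonic, $|\nabla L|\to\infty$ at infinity, and the well is its only local minimum. Its other critical points, the saddles, form a finite nonempty set near which $L$ is harmonic. At a saddle $\sigma$ of multiplicity $k$ there are $k+1$ \emph{descending} sectors, where $L<L(\sigma)$, separated by \emph{ascending} sectors. We define $B$, the basin $\cC$ and the passes as in Section~\ref{sec:mb}. The well is a strict local minimum, so $B$ exceeds the value of $L$ there.

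\begin{lem}\label{lem:basin}
Let $L$ be a landscape.
\begin{enumerate}[label=(\roman*)]
\item The descending sectors at a saddle $\sigma$ lie in different components of $\{L<L(\sigma)\}$. Two components of a set $\{L<\lambda\}$ have at most one common boundary point. The same holds for nonconstant harmonic polynomials.
\item $B$ is finite, and $\cC$ is bounded and contains no saddle. The path of steepest descent from any point of $\cC$ tends to the well.
\item There is at least one pass.
\item Suppose that there is only one pass $\sigma$, and that it is simple. Then there is a bounded open set $O\supset\cC$ with piecewise smooth boundary such that $L>B$ on $\partial O\setminus\{\sigma\}$ and, near $\sigma$, $\partial O$ is the curve of steepest ascent through $\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Otherwise there is a Jordan curve in a set $\{L\le\lambda\}$ which enters and leaves a saddle of level $\lambda$ through different descending sectors. It encloses an ascending sector, contrary to the maximum principle.

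(ii) A component of $\{L<\lambda\}$ which does not contain the well has no local minimum, so it is unbounded. By (i), a bounded $\cC_\lambda$ therefore contains no saddle. Hence $B<\infty$, the set $\cC=\bigcup_{\lambda<B}\cC_\lambda$ contains no saddle, and descent from any of its points tends to the well. If $|\nabla L|\ge1$ for $|s|\ge\rho$, then following the descent gives
$$
B>L(s)\ge|s|-\rho+\min_{|\zeta|=\rho}L(\zeta),\qquad s\in\cC,\ |s|\ge\rho .
$$
Thus $\cC$ is bounded.

(iii) Near a point of $\partial\cC$ which is not a saddle, the level set is a $C^1$ arc with $\cC$ on one side and $L>B$ on the other. So this point is the center of a disc in whose closure $L>B$ outside $\overline\cC$. If there were no pass, finitely many such discs would cover $\partial\cC$. Their union $O$ with $\cC$ would have $L>B$ on $\partial O$, and so $\cC_\lambda\subset O$ for some $\lambda>B$. This contradicts the definition of $B$.

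(iv) Choose a conformal coordinate $\tau$ at $\sigma$ in which $L=B+\re\tau^2$ and the sector of $\cC$ lies in $\im\tau>0$. Let $O$ be the union of $\cC$, a small half disc $\{|\tau|<\delta,\ \im\tau>0\}$, and finitely many discs as in (iii) which cover the rest of $\partial\cC\setminus\{\sigma\}$ and stay away from the diameter.
\end{proof}

By (ii), we have
\begin{equation}\label{path}
B\le\max_\gamma L\quad\text{for every path $\gamma$ from the well to a saddle.}
\end{equation}

For landscapes $L_m$ and $L$ we write $L_m\to L$ if the wells converge, the functions and their gradients converge locally uniformly away from the well of $L$, and for large $m$ the $L_m$ are harmonic in a fixed neighborhood of the saddles of $L$.

\begin{lem}\label{lem:stab}
Suppose that $L_m\to L$.
\begin{enumerate}[label=(\roman*)]
\item $B_m\to B$, and the passes of $L_m$ accumulate only at passes of $L$. For large $m$, the basin $\cC_m$ contains any given compact subset of $\cC$ and lies in any given neighborhood of $\overline\cC$.
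\item Suppose that all passes $\sigma_j$ of $L$ are simple, and let $\sigma_{j,m}$ be the saddle of $L_m$ near $\sigma_j$. For large $m$, the passes of $L_m$ are exactly those $\sigma_{j,m}$ at which $L_m$ is smallest.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a small closed disc in $\cC$ around the well. For large $m$ the maximum principle gives $L_m\le B-c$ on it, with $c>0$. The winding number of $\nabla L_m$ along its boundary is $1$. The well has index $1$ and saddles have negative index, so the disc contains no saddle of $L_m$.

By Hurwitz's theorem, each pass of $L$ is a limit of saddles of $L_m$. Joining the well to that pass within $\cC$, we get $\limsup B_m\le B$ from \eqref{path}.

For small $\varepsilon$ the shell $\{\varepsilon\le\dist(s,\cC)\le2\varepsilon\}$ contains no saddle of $L$. Suppose that $\cC_m$ has a point beyond it. The descent from this point loses a fixed amount $\delta>0$ in the shell, and afterwards meets $\partial\cC$, where $L_m=B+o(1)$. Then $B_m\ge B+\delta+o(1)$, which is false for large $m$. So $\cC_m$ lies within distance $2\varepsilon$ of $\cC$. It follows that the passes of $L_m$ accumulate only at passes of $L$. Hence $B_m\to B$, which gives the rest of (i).

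For (ii), descend from $\sigma_{j,m}$ for a short fixed distance into the sector of $\cC$, and then follow a fixed path in $\cC$. This joins $\sigma_{j,m}$ to the well within $\{L_m<L_m(\sigma_{j,m})\}$. Therefore $B_m\le L_m(\sigma_{j,m})$, with equality exactly when $\sigma_{j,m}$ is a pass. By (i) there are no other passes.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mb}}

Set $u_*=\frac12|z|^2-B$ in $\Omega$ and $u_*=u_0$ elsewhere. The identity $H(w)+\overline{H(1/\bar w)}=h(w)h^\#(w)$ holds modulo $2\pi it_0$ on $\partial\D$, hence for all $w\ne0$. At $w=w_j$ it reads
\begin{equation}\label{dual}
\overline{\bar zs_j-g(s_j)}=H(w_j)\pmod{2\pi it_0}.
\end{equation}
Thus $L_z(s_j)=\frac12|z|^2-u_j(z)$, where $u_j=\re H(w_j)$. Where $s_j$ is simple, $u_j$ is harmonic and $\nabla u_j=s_j$.

\emph{Subharmonicity.} By Lemma~\ref{lem:stab}, $u_*$ is continuous in $\Omega$. Moreover, if the passes $s_j$, $j\in J$, of a point $z_0$ are all simple, then near $z_0$
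\begin{equation}\label{max}
u_*(z)=\max_{j\in J}u_j(z),
\end{equation}
and the passes of $z$ correspond to the indices which attain the maximum. So $\Omega\setminus\Sigma_*$ is open, and there $\psi_1$ is analytic and $u_*=\re H(\psi_1)$. Also, $u_*$ is subharmonic off the branch points. Being continuous, it is subharmonic in all of $\Omega$.

\emph{The boundary.} Let $z\to z_0\in\partial\Omega$. Exactly one $w_j$ tends to $\partial\D$, namely $h^{-1}(z)$. Its saddle tends to $z_0$, while the other saddles stay away from $\overline\Omega$. By \eqref{path}, $B(z)\to0$. On a small fixed annulus around $z_0$, $|\nabla L_z|$ is bounded from below. Since $0\le L_z<B(z)$ in $\cC(z)$, no descent path in $\cC(z)$ can cross the annulus. So the nearby saddle is the only pass, and $\psi_1=h^{-1}$ and $u_*=\re g$ near $\partial\Omega$.

Hence $\Sigma_*$ is compact and $u_*$ is subharmonic in $\C$. From its behavior at infinity,
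\begin{equation}\label{ustar}
u_*=\re V-t_0U^{\mu_*}+\ell,
\end{equation}
where $\mu_*=\Delta u_*/(2\pi t_0)$ is a probability measure on $\Sigma_*$. Comparison with \eqref{u0} gives the statements on the potentials.

\emph{The support.} We claim that every pass $\sigma$ of $z_0$ satisfies
\begin{equation}\label{subgrad}
u_*(z)\ge u_*(z_0)+\langle\sigma,z-z_0\rangle-o(|z-z_0|).
\end{equation}
If $\sigma$ has multiplicity $k$, then $L_z$ has a saddle within distance $\Boh(|z-z_0|^{1/k})$ of $\sigma$. Go from $z$ to $z_0$, then along a fixed path in $\cC(z_0)$ to $\sigma$, and then straight to this saddle. On the whole path $L_{z_0}\le B(z_0)+\Boh(|z-z_0|^{1+1/k})$. Outside any fixed neighborhood of $\sigma$, $L_{z_0}$ stays below $B(z_0)$ by a fixed amount. Now \eqref{subgrad} follows from \eqref{L} and \eqref{path}.

If $u_*$ is harmonic near $z_0$, then by \eqref{subgrad} the only pass of a nearby $z$ is $\nabla u_*(z)$. This is a smooth right inverse of $\overline S$, so the pass is simple. Thus $\supp\mu_*=\Sigma_*$.

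\emph{The graph.} Near any $z_0\in\Omega$, a substitution $z=z_0+\tau^m$ makes all $u_j$ harmonic in $\tau$. No two of them are identical, since their gradients differ. So, in a small punctured disc, the set where two of them coincide consists of finitely many disjoint analytic arcs which end at $z_0$ with definite tangents. By \eqref{max}, the number of passes is constant along each arc. Hence $\Sigma_*$ is a finite graph. Since $u_*$ is continuous, $\mu_*$ has no atoms and $\Sigma_*$ has no isolated points. The density of $\mu_*$ is given by the jump of $\nabla u_*=\overline{\xi_1}$.

Suppose that $z_0$ has two different passes. By \eqref{subgrad}, $u_*$ is not differentiable at $z_0$, so $\nabla u_*$ has different limits in two sectors of $\C\setminus\Sigma_*$ at $z_0$. Then at least two edges end at $z_0$. Therefore
\begin{equation}\label{leaf}
\text{a free endpoint of $\Sigma_*$ has a single pass, and this pass is multiple.}
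\end{equation}

Finally, the mass of $\mu_*$ inside a smooth Jordan curve $\Gamma\subset\C\setminus\Sigma_*$ is
$$
\frac1{2\pi it_0}\oint_\Gamma\xi_1\,dz=\frac1{2\pi it_0}\oint_{\psi_1(\Gamma)}dH,
$$
which is an integer. So $\Gamma$ cannot separate $\Sigma_*$, and $\Sigma_*$ is connected. \qed

\section{Asymptotic analysis. Proof of Theorem~\ref{thm:asy}}\label{sec:asy}

In this section $c$ and $C$ are positive constants independent of $n$. Put
$$
N=\frac n{t_0},\qquad F=q_{n,n}e^{N(V+\ell)},\qquad \|F\|^2=\int_D|F|^2e^{-N|\zeta|^2}dA(\zeta).
$$
The functions $e^{Ng}$ and $e^{NH}$ are single-valued, and $Fe^{-Ng}\to1$ at infinity. For entire $f$, the mean value property gives
\begin{equation}\label{repr}
\frac N\pi\int_{\D(z,\rho)}f(s)e^{N(z-s)\bar s}dA(s)=(1-e^{-N\rho^2})f(z).
\end{equation}

\subsection{The Cauchy transform}

The function
$$
\Psi(s)=\frac1\pi\int_D\frac{\overline{F(\zeta)}\,e^{N(V(\zeta)-V(s)-|\zeta|^2)}}{s-\zeta}\,dA(\zeta)
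$$
is continuous and satisfies $\bar\partial\Psi=\chi_D\overline Fe^{-N|s|^2}$. If $P$ is a polynomial of degree at most $n$, then \eqref{orth}, applied to $(P(s)-P(\zeta))/(s-\zeta)$, shows that
\begin{equation}\label{move}
P(s)e^{NV(s)}\Psi(s)=\frac1\pi\int_D\frac{P(\zeta)e^{NV(\zeta)}\overline{F(\zeta)}e^{-N|\zeta|^2}}{s-\zeta}\,dA(\zeta).
\end{equation}

\begin{lem}\label{lem:apriori}
Uniformly on compact subsets of $\C$,
\begin{equation}\label{bounds}
|F|\le CN^{1/4}e^{Nu_0},\qquad |\Psi|\le e^{-Nu_0+o(N)}.
\end{equation}
For every $\rho_0<1$ we have
\begin{equation}\label{An}
\sqrt N\,e^{Ng}\Psi=A_n+\Boh(e^{-cN})\qquad\text{in }h(\{|w|>1/\rho_0\}),
\end{equation}
where $A_n$ is analytic in this domain, vanishes at $\infty$, and is bounded uniformly in $n$ away from its boundary.
\end{lem}

\begin{proof}
By \eqref{repr} with a small fixed $\rho$ and the Cauchy--Schwarz inequality,
$$
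|F|\le C\sqrt N\,\|F\|e^{Nu_0}
$$
on $\overline\Omega$. The maximum principle for $Fe^{-Ng}$ extends this bound to $\C$.

Next, take a grid of squares of area $\pi t_0/n$. Given $s$, let $P$ be the monic polynomial whose zeros are the centers of the squares contained in $\Omega$, except for the center nearest to $s$. Then $\deg P\le n$, and $\frac1n\log|P|$ is a Riemann sum for $-U^{\mu_0}$. The zeros within distance $\delta$ of $s$ contribute $\Boh(\delta^2\log\frac1\delta)+o(1)$ to its value at $s$. Hence, uniformly for $s$ and $\zeta$ in compact sets,
$$
|Pe^{N(V+\ell)}|(\zeta)\le e^{Nu_0(\zeta)+o(N)},\qquad |Pe^{N(V+\ell)}|(s)= e^{Nu_0(s)+o(N)}.
$$
Since $2u_0\le|\zeta|^2$ on $D$, \eqref{move} gives $|\Psi|\le\|F\|e^{-Nu_0+o(N)}$.

Let $\eta$ be a smooth function which equals $1$ near $\C\setminus\Omega$ and vanishes in $\Omega$ outside a thin collar. By \eqref{quad} and the definition of a cut-off, we have $\frac12|\zeta|^2-\re g\ge c\dist(\zeta,\partial\Omega)^2$ on $D\cap\supp\eta$. Taking $P=q_{n,n}$ in \eqref{move}, we see that $e^{Ng}\Psi\sim\|F\|^2/(\pi s)$ at infinity. So the Cauchy--Green formula gives
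$$
\eta e^{Ng}\Psi(s)=\frac1\pi\int\frac{\varrho(\zeta)}{s-\zeta}\,dA(\zeta),\qquad \int\varrho\,dA=\|F\|^2,
$$
where
$$
\varrho=\chi_D\,\eta\,e^{Ng-N|\zeta|^2}\,\overline F+(\bar\partial\eta)\,e^{Ng}\Psi .
$$
The second term is $\Boh(e^{-cN}\|F\|)$. By the Cauchy--Schwarz inequality, the first has $L^1$ norm at most $CN^{-1/4}\|F\|$. Therefore $\|F\|\le CN^{-1/4}$, which proves \eqref{bounds}, and $\int|\varrho|\,dA\le CN^{-1/2}$. Moreover, $\varrho$ is exponentially small outside any neighborhood of $\overline\Omega$. We obtain \eqref{An} by restricting the integral to the interior of the curve $h(\{|w|=1/\rho_0\})$.
\end{proof}

\subsection{An integral representation}

Fix $z_0\in\Omega_D\setminus\Sigma_*$, and let $O$ be given by Lemma~\ref{lem:basin}(iv) for $L_{z_0}$. Green's theorem gives
\begin{equation}\label{green}
\frac N{2\pi i}\oint_{\partial O}e^{N\bar zs}\Psi(s)\,ds=\overline{\frac N\pi\int_{O\cap D}F(s)e^{N(z-s)\bar s}\,dA(s)} .
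\end{equation}

\begin{lem}\label{lem:repr}
For entire functions $F$ which satisfy the first bound in \eqref{bounds}, and uniformly for $z$ near $z_0$,
$$
\frac N\pi\int_{O\cap D}F(s)e^{N(z-s)\bar s}\,dA(s)=F(z)+\Boh\big(e^{N(u_*(z)-c)}\big).
$$
\end{lem}

\begin{proof}
Put $\kappa_z(s)=\frac12|s-z|^2+R(s)=L_z(s)+2R(s)$. Then
\begin{equation}\label{kappa}
|F(s)e^{N(z-s)\bar s}|\le CN^{1/4}e^{N(\frac12|z|^2-\kappa_z(s))}.
\end{equation}
The compact set $Z=\{s\in\overline O\cap D \mid \kappa_{z_0}(s)\le B(z_0)\}$ contains $z_0$. By \eqref{wide} it does not meet $\partial D$. It does not meet $\partial O$ either. Indeed, $L_{z_0}>B(z_0)$ on $\partial O$ except at the pass, and $R>0$ at the pass if it lies in $D$.

Choose a smooth $\eta$ with compact support in the interior of $O\cap D$ and equal to $1$ near $Z$. By the Cauchy--Green formula,
$$
F(z)=\frac1\pi\int\Big(N\eta(s)+\frac{\bar\partial\eta(s)}{z-s}\Big)F(s)e^{N(z-s)\bar s}\,dA(s).
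$$
For $z$ near $z_0$ we have $\kappa_z\ge B(z)+2c$ on the part of $O\cap D$ where $\eta\ne1$. The lemma follows from \eqref{kappa}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:asy}}

Since $B$ is continuous and tends to $0$ at $\partial\Omega$, the set in the theorem is open. Choose $\rho_2<\rho_1<\rho_0<1$ so close to $1$ that $h(\{|w|\ge\rho_2\})$ lies in this set and $\psi_1=h^{-1}$ there.

Let $z_0$ be as above, with $|\psi_1(z_0)|\le\rho_1$. For $z$ near $z_0$ put $w=\psi_1(z)$, so that the pass of $z$ is $\sigma=h(1/\bar w)$. By \eqref{bounds},
\begin{equation}\label{contourbound}
|e^{N\bar zs}\Psi(s)|\le e^{N(\frac12|z|^2-L_z(s))+o(N)}.
\end{equation}
Hence the part of $\partial O$ outside a small neighborhood of the pass contributes $\Boh(e^{N(u_*(z)-c)})$ to \eqref{green}. On the remaining arc we insert \eqref{An}, with an error of the same kind. The integrand is then analytic, with phase $\bar zs-g(s)$ and a uniformly bounded amplitude $A_n$. The saddle point method and Lemma~\ref{lem:repr} give, uniformly near $z_0$,
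$$
\overline{F(z)}=\frac{e^{N(\bar z\sigma-g(\sigma))}}{\sqrt{-2\pi S'(\sigma)}}\big(A_n(\sigma)+\Boh(N^{-1})\big).
$$
The sign of the root is fixed by the fact that the basin lies to the left of the contour. So it is independent of $n$ and continuous in $z$.

Now use \eqref{dual} and the identity $-\overline{S'(\sigma)}=w^2h'(w)/\overline{h'(1/\bar w)}$. We get
\begin{equation}\label{bn}
F(z)e^{-NH(w)}\sqrt{h'(w)}=b_n(w)+\Boh(N^{-1}),
\end{equation}
where
$$
b_n(w)=\frac1{\sqrt{2\pi}\,w}\,\overline{A_n(h(1/\bar w))\sqrt{h'(1/\bar w)}}.
$$
Since $A_n(\infty)=0$, the function $b_n$ is analytic in the whole disc $|w|<\rho_0$.

On the circle $|w|=\rho_1$, the left-hand side of \eqref{bn} is the restriction of a function analytic in $|w|\ge\rho_1$, with value $\pm\sqrt r$ at infinity. Taking Cauchy integrals over this circle, we find
$$
b_n(w)=\pm\sqrt r+\Boh(N^{-1}),\qquad |w|\le\rho_2 .
$$
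We insert this in \eqref{bn}. This proves \eqref{asy} on compact subsets of $\Omega_D\setminus\Sigma_*$ where $|\psi_1|\le\rho_2$. In particular it holds on $h(\{|w|=\rho_2\})$, and by the maximum principle it holds outside this curve. As $\rho_2$ can be arbitrarily close to $1$, the first part of the theorem follows.

If $D$ is wide, then by \eqref{asy} the zeros tend to $\Sigma_*$. By \eqref{asy} and \eqref{ustar}, every weak limit $\nu$ of $(\mu_n)$ has $U^\nu=U^{\mu_*}$ off $\Sigma_*$, hence almost everywhere. Taking Laplacians gives $\nu=\mu_*$. \qed

\section{The cubic model. Proof of Theorem~\ref{thm:cubic}}\label{sec:cubic}

Throughout this section $d=2$.

\subsection{Existence of wide cut-offs}

\begin{lem}\label{lem:ineq}
Let $z\in\Omega$ and $\zeta\notin\overline\Omega$. If $|\overline{S(\zeta)}-z|\ge|\zeta-z|$, then $|s_j-z|<|\zeta-z|$ for some saddle $s_j$ of $L_z$.
\end{lem}

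\begin{proof}
We have $h(w)-z=rw^{-2}\prod_k(w-w_k)$. After a rotation, $\zeta=h(1/\rho)$ with $0<\rho<1$, and then $\overline{S(\zeta)}=h(\rho)$. Put $x_k=(\rho-w_k)/(1-\rho w_k)\in\D$. The hypothesis becomes $|x_1x_2x_3|\ge\rho$. Since
$$
\frac{1-\bar w_jw_k}{1-\rho w_k}=\frac{1-\bar x_jx_k}{1-\rho\bar x_j},
$$
we have
$$
f_j:=\frac{|s_j-z|}{|\zeta-z|}=\frac\rho{|w_j|}\prod_{k=1}^3\frac{|1-\bar w_jw_k|}{|1-\rho w_k|}=\frac{\rho\prod_k|1-\bar x_jx_k|}{|x_j-\rho|\,|1-\rho x_j|^2}.
$$
Write $\rho=e^{-\alpha}$ and $x_j=e^{-\alpha_j+i\theta_j}$, so that $\varepsilon:=\alpha-\sum\alpha_j\ge0$. For $\{j,k,l\}=\{1,2,3\}$ put
\begin{align*}
y_j&=\tfrac12(e^{i\theta_j}-1), & b_j&=\sinh\tfrac{\alpha_k+\alpha_l}2,\\
\delta_j&=\big(b_j^2+|y_k-y_l|^2\big)^{1/2}, & \gamma_j&=\big(\sinh^2\tfrac{\alpha-\alpha_j}2+|y_j|^2\big)^{1/2}.
\end{align*}
The identity $|1-e^{-t+i\theta}|^2=4e^{-t}(\sinh^2\frac t2+\sin^2\frac\theta2)$ and the inequality between arithmetic and geometric means give
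$$
f_j=\frac{e^{\varepsilon/2}\,\delta_k\delta_l\sinh\alpha_j}{\gamma_j(\gamma_j^2+\sinh\alpha\sinh\alpha_j)}\le\frac{\delta_k\delta_l}{2\gamma_j^2}\sqrt{p_j},\qquad p_j=\frac{e^\varepsilon\sinh\alpha_j}{\sinh\alpha}.
$$
We have $\sinh\alpha\ge e^\varepsilon\sinh(\sum\alpha_j)\ge e^\varepsilon\sum\sinh\alpha_j$, so $\sum p_j\le1$. If all $f_j\ge1$, it follows that
\begin{equation}\label{upper}
\frac{\sum_j\delta_j\gamma_j^2}{\delta_1\delta_2\delta_3}\le\frac12\sum_j\sqrt{p_j}\le\frac{\sqrt3}2 .
\end{equation}

On the other hand, $\gamma_j^2\ge b_j^2+|y_j|^2$. With $\delta=\sum\delta_j$,
$$
\delta\sum_j\delta_j|y_j|^2=\Big|\sum_j\delta_jy_j\Big|^2+\sum_j\delta_k\delta_l|y_k-y_l|^2\ge\sum_j\delta_k\delta_l(\delta_j^2-b_j^2).
$$
Therefore
$$
\sum_j\delta_j\gamma_j^2\ge\delta_1\delta_2\delta_3+\sum_jb_j^2\Big(\delta_j-\frac{\delta_k\delta_l}\delta\Big).
$$
Let $\delta_1$ be the smallest of the $\delta_j$. The terms with $j=2,3$ are nonnegative. Put $\tau=\delta_1/\sqrt{\delta_2\delta_3}$. If the term with $j=1$ is negative, then, because $b_1\le\delta_1$ and $\delta\ge2\sqrt{\delta_2\delta_3}$, its modulus is at most
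$$
\delta_1\delta_2\delta_3\big(\tfrac\tau2-\tau^2\big)\le\tfrac1{16}\delta_1\delta_2\delta_3 .
$$
So the left-hand side of \eqref{upper} is at least $15/16>\sqrt3/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}(i)]
Let $z\in\Omega$ and $m=\min_j|s_j-z|$. Outside $\overline\Omega$ we have $\nabla R=\zeta-\overline{S(\zeta)}$. By Lemma~\ref{lem:ineq}, $\langle\nabla R(\zeta),\zeta-z\rangle>0$ on $\overline{\D(z,m)}\setminus\overline\Omega$. Integrating along rays from $z$, we get $R>0$ on this set. Hence $L_z<m^2/2$ on the segment from $z$ to its nearest saddle, and \eqref{path} gives $2B(z)<m^2$.

It follows that $R>0$ on $K\setminus\overline\Omega$. The set $K$ is compact, so by \eqref{quad} its small compact neighborhoods are cut-offs. If $D\supset K$ is a cut-off and $\zeta\in\partial D$, then $\frac12|\zeta-z|^2\ge B(z)$ and $R(\zeta)>0$. This gives \eqref{wide}.
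\end{proof}

\subsection{The position of the passes}

Fix $z\in\Omega$, and factor
$$
2\partial L_z(s)=\cE(s)\Phi'(s),\qquad \Phi'(s)=\frac1{s-z}\prod_{j=1}^3\frac{s_j-s}{s_j-z}.
$$
The next proof shows that $\cE$ is a multiple of the exponential transform of $\Omega$ \cite{GP}. The bound on its argument belongs to the classical theory of that transform, and we include the computation.

\begin{lem}\label{lem:exp}
$\re\cE(s)>0$ for all $s\ne z$.
\end{lem}

\begin{proof}
The function $\cE(s)/|s-z|^2$ is continuous and has no zeros in $\C$, and it is analytic in $\Omega$. Outside $\Omega$, $\cE$ is analytic. From $s_j-z=r\bar w_j^{-1}\prod_k(1-\bar w_jw_k)$ and $t_3=\bar a_2/r^2=-\bar w_1\bar w_2\bar w_3/r$ we get
$$
\cE(\infty)=t_3\prod_j(z-s_j)=r^2\prod_{j,k}(1-\bar w_jw_k)>0 .
$$
Since $\bar\partial\log\cE=\chi_\Omega/(\bar s-\bar z)$, it follows that
$$
\cE(s)=\cE(\infty)\exp\Big(\frac1\pi\int_\Omega\frac{dA(\zeta)}{(s-\zeta)(\bar\zeta-\bar z)}\Big).
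$$
Substitute $\zeta=z+(s-z)\tau$ with $\tau=x+iy$. The imaginary part of the integrand becomes $y|\tau|^{-2}|1-\tau|^{-2}$. It is odd in $y$, and its integral over the upper half plane is $\int_0^\infty2\pi(1+4y^2)^{-1}dy=\pi^2/2$. As $\Omega$ is bounded, $|\arg\cE|<\pi/2$.
\end{proof}

For a pass $\sigma$, let $e_\sigma$ be the unit vector which bisects the sector of the basin at $\sigma$.

\begin{lem}\label{lem:hull}
Let $\sigma$ be a pass of $z$.
\begin{enumerate}[label=(\roman*)]
\item $\sigma$ is not in the convex hull of $z$ and the other passes.
\item If $\sigma$ is double and $\sigma'$ is another pass, then $\langle\sigma'-\sigma,e_\sigma\rangle>0$.
\end{enumerate}
\end{lem}

\begin{proof}
By an affine change of $s$ we may assume that $z=0$ and $\sigma=s_1=1$, so that $\Phi'=s^{-1}\prod_j(1-s/s_j)$. We may also assume that the multiplicity $k$ of $\sigma$ is $1$ or $2$.

\emph{A barrier.} There are $k+1$ lines of steepest ascent of $\re\Phi$ issuing from $\sigma$. If one of them reaches a saddle, continue it along any ascending line. In this way each tends to infinity. They do not meet again. Otherwise two of them would bound a Jordan domain, and all but finitely many ascending lines in that domain could neither leave it nor end at a saddle. So their union $\Gamma$ divides the plane into $k+1$ simply connected \emph{compartments}.

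Along these lines $d\Phi>0$. By Lemma~\ref{lem:exp}, $L_z>B(z)$ on $\Gamma\setminus\{\sigma\}$. Hence $0$ and all other passes lie in one compartment. On the closure of any other compartment $\Phi$ is single-valued, and $\Phi-\Phi(\sigma)\ge0$ on the boundary.

Number the compartments by $m$ modulo $k+1$, according to the interval $(2\pi m,2\pi m+2\pi)$ in which a continuous branch of $\arg(\Phi-\Phi(\sigma))$ lies near $\sigma$. Consider the segment from $\sigma$ to $0$ or to another pass. Suppose that, in its interior, $\arg d\Phi$ stays in an open subinterval of $(2\pi m,2\pi m+2\pi)$ of length at most $\pi$. Then $\Phi-\Phi(\sigma)$ stays in an open convex cone which avoids $[0,\infty)$. The segment starts in compartment $m$, and it could not leave it if that compartment did not contain $0$. So compartment $m$ contains $0$. We say in this case that the segment \emph{has type $m$}. Two such segments must have the same type.

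\emph{The case $k=1$.} Along a segment which leaves $1$ in the direction $\vartheta$,
$$
\arg d\Phi=\pi+2\vartheta+\arg(1-s/s_2)+\arg(1-s/s_3)-\arg s .
$$
Suppose first that $s_2\in(1,\infty)$ is a pass. If $s_3$ is not real, we may assume by reflection that $\im s_3<0$. Then $\arg(1-s/s_3)\in(-\pi,0)$ for $s>0$. The segment to $0$ (with $\vartheta=\pi$) has type $1$ and the segment to $s_2$ has type $0$, which is impossible.

If $s_3$ is real, then by Lemma~\ref{lem:exp} the derivative of $L_z$ along $(0,\infty)$ has the sign of $\Phi'$. From $L_z(1)=L_z(s_2)$ we get $1<s_3<s_2$, and $L_z<B(z)$ on $(0,1)\cup(1,s_2)$. So $[0,s_2]$ meets $\Gamma$ only at $1$, where it crosses at a right angle. Then $0$ and $s_2$ lie in different compartments, which is again impossible.

If (i) fails in any other way, then $s_2$ and $s_3$ are both passes, $\im s_2>0>\im s_3$ after relabeling, and $\theta_2+\theta_3\le\pi$. Here we put
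$$
\theta_j=|\arg(s_j-1)|,\qquad\omega_j=|\arg s_j|>0,\qquad\beta_j=\theta_j-\omega_j>0 .
$$
On the segment to $0$ we have $\arg d\Phi\in(3\pi-\beta_3,3\pi+\beta_2)$, so it has type $1$.

The numbers $2\theta_2+\beta_2-\beta_3$ and $2\theta_3+\beta_3-\beta_2$ have sum at most $2\pi$. By reflection we may assume that the first is at most $\pi$. On the segment to $s_2$, $\arg d\Phi$ then starts from the value $\pi+2\theta_2+\beta_2-\beta_3\le2\pi$. Along this segment $\arg s$ increases strictly, by $\omega_2$ in total, and $\arg(s_3-s)$ decreases by at most $\pi-\theta_2-\theta_3$. So $\arg d\Phi$ decreases strictly, by less than $\pi$, and its final value is at least $2\theta_2+2\beta_2+\omega_3>0$. This segment has type $0$, a contradiction.

\emph{The case $k=2$.} Let $\sigma'=s_3$ be a pass, with $\im s_3\ge0$ after a reflection. Now
$$
\arg d\Phi=3\vartheta+\arg(1-s/s_3)-\arg s .
$$
If $s_3>0$, then $L_z$ is strictly monotone between $1$ and $s_3$, which is impossible. This proves (i).

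Put $\theta=\arg(s_3-1)$, $\omega=\arg s_3$ and $\beta=\theta-\omega$, so that $0<\omega\le\theta\le\pi$. On the segment to $0$ we have $\arg d\Phi\in[3\pi,3\pi+\beta]$, so it has type $1$. If $3\theta+\beta\le2\pi$, then on the segment to $s_3$ we have $\arg d\Phi\in(3\theta+\beta-\omega,3\theta+\beta)$, which would give type $0$. Therefore $|3\theta+\beta-3\pi|<\pi$.

The vector $e_\sigma$ points into compartment $1$, and $\cE(\sigma)\,d\Phi$ is negative to leading order in its direction. By Lemma~\ref{lem:exp}, $e_\sigma=e^{i\vartheta}$ with $|3\vartheta+\beta-3\pi|<\pi/2$. Hence $|\theta-\vartheta|<\pi/2$, which is (ii).
\end{proof}

We also need to know how an edge can end at a branch point.

\begin{lem}\label{lem:edge}
Suppose that an edge of $\Sigma_*$ ends at $z_0$, and that two different passes $\sigma_\pm(z)$ tend to the same pass $\sigma$ as $z\to z_0$ along it. Then the edge leaves $z_0$ in the direction $e_\sigma$. Moreover, if $\sigma$ has multiplicity $k$, then $(\sigma_\pm(z)-\sigma)/|z-z_0|^{1/k}$ have distinct limits, which are mirror images in the line $\R e_\sigma$.
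\end{lem}

\begin{proof}
Rotate so that $e_\sigma=1$. Then $S(s)-\bar z_0\sim-c(s-\sigma)^k$ with $c>0$. Put $s=\sigma+\varepsilon\tau$, where $c\varepsilon^k=|z-z_0|$. As $z\to z_0$ along the edge,
$$
\frac{L_z(s)-L_z(\sigma)}{c\varepsilon^{k+1}}\longrightarrow p(\tau)=\re\Big(x\tau-\frac{\tau^{k+1}}{k+1}\Big),
$$
where $-\bar x$ is the unit tangent of the edge. The two passes tend to distinct roots $\tau_\pm$ of $\tau^k=x$, with a common value $\lambda=p(\tau_\pm)=\frac k{k+1}\re\tau_\pm^{k+1}$. It follows that $(\tau_+\tau_-)^{k+1}=1$. So the reflection $\tau\mapsto\tau_+\tau_-\bar\tau$ preserves $p$ and exchanges $\tau_+$ and $\tau_-$.

Every component of $\{p<\lambda\}$ contains the tail of one of the $k+1$ rays $\tau^{k+1}>0$. Along each such ray $L_z$ decreases, from a large fixed $|\tau|$ up to a small fixed distance from $\sigma$. By Lemmas~\ref{lem:basin}(i) and \ref{lem:stab}(i), only the positive ray leads into $\cC(z)$. Paths in $\{p<\lambda\}$ lie in $\{L_z<B(z)\}$ for $z$ close to $z_0$. Hence the component $W$ which contains the positive tail contains no other tail, and both $\tau_+$ and $\tau_-$ lie on $\partial W$.

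By Lemma~\ref{lem:basin}(i), $W$ coincides with its mirror image. So the reflection preserves the positive axis, which means that $\tau_-=\bar\tau_+$ and $x=\pm1$. Suppose that $x=1$. Then $(0,1)\cup[0,\tau_+]\cup W\cup(1,\infty)$ is a connected subset of $\{p<p(1)\}$ which meets both descending sectors at $1$. This contradicts Lemma~\ref{lem:basin}(i), so $x=-1$.
\end{proof}

\subsection{The support is a tree}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}(ii)]
The graph $\Sigma_*$ is connected and has at most three free endpoints. So it suffices to exclude a bounded component $G$ of $\C\setminus\Sigma_*$.

Let $B$ attain its minimum over $\overline G$ at $z_0$. In $G$ we have $\nabla B(z)=z-\sigma(z)\ne0$, where $\sigma(z)$ is the pass, so $z_0\in\partial G$. Take a sector of $G$ at $z_0$ between consecutive edges $\Gamma_1$ and $\Gamma_2$. In this sector $\sigma(z)$ tends to a pass $\sigma$ of $z_0$, and
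$$
B(z)=B(z_0)+\langle z_0-\sigma,z-z_0\rangle+o(|z-z_0|).
$$
By minimality, the opening of the sector is at most $\pi$. Let $\nu_1$ and $\nu_2$ be the outer unit normals of the two edges at $z_0$. If the opening is zero, then $\nu_1=-\nu_2$. Otherwise, minimality shows that $\sigma-z_0$ is a nonnegative combination of $\nu_1$ and $\nu_2$. In both cases
\begin{equation}\label{cone}
0\in\conv\{z_0-\sigma,\nu_1,\nu_2\}.
\end{equation}

On $\Gamma_i$ there is a second pass $\sigma_i(z)$. By \eqref{max}, $\sigma_i(z)-\sigma(z)$ is an outer normal of the sector. If neither $\sigma_i(z)$ tends to $\sigma$, then \eqref{cone} contradicts Lemma~\ref{lem:hull}(i).

So suppose that $\sigma_1(z)\to\sigma$. Then $\sigma$ is multiple, and by Lemma~\ref{lem:edge} the edge $\Gamma_1$ has direction $e_\sigma$. Along it, $u_*(z)=u_*(z_0)+\langle\sigma,z-z_0\rangle+o(|z-z_0|)$. By \eqref{subgrad} and Lemma~\ref{lem:hull}(ii), $z_0$ has no other pass. Hence $\sigma_2(z)\to\sigma$ as well, so $\Gamma_2$ also has direction $e_\sigma$, and the opening is zero.

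But then $(\sigma(z)-\sigma)/|z-z_0|^{1/k}$ has the same limit along both edges. By Lemma~\ref{lem:edge}, both normals point from this limit to its mirror image. So $\nu_1=\nu_2$, which contradicts $\nu_1=-\nu_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}(iii)]
Let $\Sigma'$ be the support of the measure in \cite{BS}. The two measures have the same potential near infinity. So it suffices to show that $\Sigma_*\cup\Sigma'$ has connected complement. Note that the tree $\Sigma_*$ is symmetric with respect to $\R$. We use the following facts from \cite[Theorems~2.6, 2.9 and 2.10, and Sections~5.4 and 6]{BS}.

In the one-cut region all branch points are real and $\Sigma'\subset\R$. A symmetric tree with real free endpoints is contained in $\R$, and we are done.

In the three-cut region the branch points are $z_0\in\R$ and $z_2=\bar z_1$, with $\im z_2>0$. Three curves issue from $z_2$ along which the two functions $u_j$ that merge at $z_2$ coincide. The set $\Sigma'$ consists of one of them, followed up to its first real point $z_*$, together with its conjugate and $[z_*,z_0]$. The curve is the one obtained by continuous deformation from $t_1=0$, where it is the segment $[0,z_2]$.

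By symmetry, $z_1$ and $z_2$ are free endpoints of $\Sigma_*$. So $\Sigma_*$ consists of an arc from $z_2$ to a real point, its conjugate, and possibly the segment from that point to $z_0$. By Lemma~\ref{lem:hull}(i) and \eqref{max}, a point with three different passes is a triple junction. Hence the arc is one of the same three curves. By \eqref{leaf} and Lemma~\ref{lem:edge} its initial direction is $e_\sigma$, which depends continuously on $(t_0,t_1)$ by Lemma~\ref{lem:stab}. For $t_1=0$ the arc is $[0,z_2]$, by the dihedral symmetry of $\Omega$. So it is always the curve chosen in \cite{BS}, and $\Sigma_*\subset\Sigma'$.
\end{proof}

\section{Small time. Proof of Theorem~\ref{thm:small}}\label{sec:small}

\subsection{The cut-off}

\begin{lem}\label{lem:smallcut}
Consider polynomial curves of a fixed degree such that $r\to0$ and the coefficients of $h/r$ tend to those of $w+a/w$, where $|a|<1$. Let $D$ be a compact neighborhood of $0$ on which $|z|^2-2\re V\ge c|z|^2$, with $c>0$ independent of $r$. Then $D$ is a cut-off for small $r$. Moreover, $L_z-\re V\to0$ locally uniformly, and uniformly in $z\in\Omega$.
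\end{lem}

\begin{proof}
For the limiting ellipse or disc, $|S'|=|\bar a-w^{-2}|/|1-aw^{-2}|<1$ in the exterior. So its function $R$ is strictly convex along the outer normals, and hence positive outside the closed domain. After rescaling by $r$, the estimate \eqref{quad} is uniform in $r$. Thus, for any fixed $M$ and small $r$, we have $R>0$ on $\{|z|\le Mr\}\setminus\overline\Omega$.

Evaluating \eqref{u0} at $0\in\Omega$ gives $\ell=t_0U^{\mu_0}(0)$. Since $t_0\le r^2$, it follows that
$$
|u_0(z)-\re V(z)|\le r^2\big(C+\log(1+|z|/r)\big).
$$
This gives $R>0$ on $D\cap\{|z|\ge Mr\}$ if $M$ is large. It also gives the last claim.
\end{proof}

Let $V$ and $D$ be as in Theorem~\ref{thm:small}. By \cite{EF}, or \cite[Theorem~2.5 and its proof]{E}, for small $t_0$ there is a polynomial curve with data $(V,t_0)$, and its coefficients satisfy
$$
a_j=r^j\big(\bar t_{j+1}+\Boh(r^2)\big),\qquad t_0\sim(1-|t_2|^2)r^2 .
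$$
So Lemma~\ref{lem:smallcut} applies with $a=\bar t_2$. There is a segment $(0,s_0]$ on which $\re V<0$. For small $t_0$, the path from $z\in\Omega$ through $0$ to $s_0$ ends at a point where $L_z<0$. It therefore leaves the basin, and $B(z)$ is at most the maximum of $L_z$ on it. Thus $\max B\to0$, and $D$ is wide for small $t_0$.

\subsection{The limiting landscapes}

Rotate so that $t_k>0$. If $k=2$, put $z=rx$ and replace $s$ by $rs$. Then $r^{-2}L_z$ converges to the landscape $L^x$ of the limiting ellipse.

If $k\ge3$, put $\lambda=(t_0/t_k)^{1/k}$ and $z=t_0x/\lambda$, and replace $s$ by $\lambda s$. Since $t_0/\lambda=o(r)$, we have $z\in\Omega$ for bounded $x$. Since $r=o(\lambda)$, formulas \eqref{u0} and \eqref{L} show that $L_z/t_0$ converges, up to an additive constant, to
$$
L^x(s)=\log|s|+\tfrac1k\re s^k-\langle x,s\rangle .
$$

For $k=2$ let $T$ be the segment between the foci of the ellipse. For $k\ge3$ let $T$ be the star $\{x \mid x^k\in[0,x_c^k]\}$, where $x_c=k(k-1)^{1/k-1}$.

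\begin{lem}\label{lem:model}
$L^x$ has one simple pass if $x\notin T$, and one double pass if $x$ is one of the $k$ tips of $T$. For $k\ge3$ and $x=0$, its passes are the $k$ simple saddles $s^k=-1$. At all other points of $T$ it has exactly two passes, both simple.
\end{lem}

\begin{proof}
Let $k=2$. There are two saddles, and $u_1-u_2$ is a real multiple of $\re\int_{2\sqrt a}^x\sqrt{y^2-4a}\,dy$. The zero set of the subharmonic function $|u_1-u_2|$ contains $T$ and contains no Jordan curve. By Theorem~\ref{thm:mb}, the graph $\Sigma_*$ of the ellipse is a connected subset of it whose free endpoints are foci. So it equals $T$.

Let $k\ge3$. The saddles solve $s^{k-1}+1/s=\bar x$. A multiple saddle is double and occurs only at a tip, with $(k-1)s^k=1$. The case $x=0$ follows by symmetry. Otherwise we may assume, again by symmetry, that $x=|x|e^{i\alpha}$ with $0\le\alpha\le\pi/k$. On the circle $s=\rho e^{i\theta}$,
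$$
L^x=\log\rho+\tfrac1k\rho^k\cos k\theta-|x|\rho\cos(\theta-\alpha).
$$
Folding $\theta$ into $[0,\pi/k]$ by the symmetries of $\cos k\theta$ does not increase its distance to $\alpha$. On $[0,\alpha]$ the function $L^x$ decreases. On $(\alpha,\pi/k)$ its derivative changes sign at most once, from negative to positive, because $\sin k\theta/\sin(\theta-\alpha)$ is strictly decreasing. So the minimum $m(\rho)$ over the circle is attained at a unique $\theta(\rho)\in[0,\pi/k]$. The only other possible minimum point is $-\theta(\rho)$, when $\alpha=0$.

The curve $\rho e^{i\theta(\rho)}$ joins $0$ to $\infty$, and $m\to-\infty$ at both ends. Let $m$ be largest at $\rho_*$. This curve and the circle $|s|=\rho_*$ show that $B=m(\rho_*)$. By Lemma~\ref{lem:basin}(i), a pass is on the boundary of both the basin and an unbounded component of $\{L^x<B\}$. So it is a minimum point on the circle.

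Hence there is a single pass if $\alpha>0$. If $0<x<x_c$, there is no positive saddle, so there are two conjugate passes. If $x\ge x_c$, the smallest positive saddle $\rho$ satisfies $(k-1)\rho^k\le1$. Then $x\ge k\rho^{k-1}$, so that $\theta(\rho)=0$. As $L^x$ increases on $(0,\rho)$, \eqref{path} gives $B\le m(\rho)$. We may thus take $\rho_*=\rho$, and $\rho$ is the only pass.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:small}}

It remains to describe $\Sigma_*$, which we do in the variable $x$. Fix a compact neighborhood $X$ of $T$, contained in the ellipse if $k=2$. Fix also small discs around the tips and, if $k\ge3$, around $0$. We apply Lemmas~\ref{lem:stab} and \ref{lem:model} as $t_0\to0$.

Outside the discs, $\Sigma_*\cap X$ lies close to $T$. There it is the zero set of a difference $u_i-u_j$ which, after rescaling, converges to a harmonic function with nonzero gradient. So it consists of arcs which are $C^1$-close to the corresponding parts of $T$. As $\Sigma_*$ is connected and misses $\partial X$, it is contained in $X$.

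In the disc around a tip, only two saddles can be passes, and they merge at a single simple branch point. The set where their values coincide consists of three arcs from that point to the boundary circle. The graph $\Sigma_*$ meets the circle once, and by \eqref{leaf} it can end in the disc only at the branch point. So it consists there of one of the three arcs.

In the disc around $0$ we have \eqref{max} with $k$ functions $u_j$. Their rescaled gradients are close to the roots $e_j$ of $s^k=-1$. If $u_j$ is strictly the largest at some point, it remains so as we move in the direction $e_j$. So every point of the disc outside $\Sigma_*$ can be joined to the boundary circle without meeting $\Sigma_*$. By \eqref{leaf}, there are no free endpoints in this disc.

Hence $\C\setminus\Sigma_*$ is connected, and $\Sigma_*$ is a tree with $k$ free endpoints. The last statement follows from Theorems~\ref{thm:mb} and \ref{thm:asy}. \qed

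\section{The counterexamples. Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

\subsection{A cut-off with a hole}

If $z\in\Omega$ is at a small distance $\delta$ from $\partial\Omega$, then $B(z)\sim\delta^2$ by \eqref{quad}. So $z$ and a point $\zeta$ just beyond the nearest boundary point form a pair as in (i).

Now take any such pair. On $[z,\zeta]$ we have $L_z\le\frac12|\zeta-z|^2<B(z)$, so $\zeta\in\cC(z)$. This property and the inequality $\kappa_z(\zeta)<B(z)$ persist when $z$ moves slightly. We may therefore assume that they hold at a point $z_0\notin\Sigma_*$. Put $4\delta=B(z_0)-\kappa_{z_0}(\zeta)$, and take $O$ as in Section~\ref{sec:asy}.

Let $F$ and $\Psi$ belong to the cut-off $D\setminus\D(\zeta,\varepsilon)$, and put
$$
I(z)=\frac N\pi\int_{\D(\zeta,\varepsilon)}F(s)e^{N(z-s)\bar s}\,dA(s),\qquad f(z)=I(z)e^{-Ng(\zeta)-N(z-\zeta)\bar\zeta}.
$$
We use \eqref{green} and \eqref{contourbound} for this cut-off, and Lemma~\ref{lem:repr} for $D$. They give
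$$
I(z)=F(z)+\Boh\big(e^{N(u_*(z_0)+\delta)}\big)
$$
in a small disc $U$ around $z_0$ which does not depend on $\varepsilon$.

Suppose that $\mu_n\to\mu_*$. By the principle of descent \cite[Theorem~I.6.8]{ST} and the continuity of $u_*$, we have $|F|\le e^{Nu_*+o(N)}$ on compact sets. The modulus of $I/f$ is $e^{N(\frac12|z|^2-\kappa_z(\zeta))}$. Hence, if $U$ is small enough, $|f|\le e^{-N\delta}$ on $U$ for large $n$.

By \eqref{kappa}, the entire function $f$ also satisfies $|f|\le e^{CN\varepsilon+o(N)}$ on a fixed large disc around $z_0$, with $C$ independent of $\varepsilon$. For small $\varepsilon$, Hadamard's three circles theorem gives $f(\zeta)\to0$. But by \eqref{repr} and Theorem~\ref{thm:asy},
$$
f(\zeta)=(1-e^{-N\varepsilon^2})F(\zeta)e^{-Ng(\zeta)}\longrightarrow\sqrt{r\psi_1'(\zeta)}\ne0 .
$$
This contradiction proves (i).

\subsection{A support with a closed curve}

We construct a landscape which violates Lemma~\ref{lem:hull}(i). For $0<\beta\le1$ and an integer $k\ge3$, put
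$$
P(y)=(1-y)\Big(1-\frac y2\Big)\Big(1+\frac y\beta\Big),\qquad L^{\beta,x}(s)=\re\int_1^s\frac{P(\tau^k)}\tau\,d\tau-\langle x,s\rangle .
$$
For $x=0$ the saddles are simple, and they are given by $s^k=1$, $s^k=2$ and $s^k=-\beta$. At a saddle with $s^k=2$, the reflection in the line $\R s$ preserves the basin and exchanges the two descending sectors. By Lemma~\ref{lem:basin}(i), such a saddle is not a pass.

We call the saddles with $s^k=1$ \emph{outer} and those with $s^k=-\beta$ \emph{inner}, and we keep these names under small perturbations. The landscape increases along the segments from $0$ to these saddles. So the passes are those among them which have the lowest value. The outer value minus the inner value is
$$
\frac1k\,\mathrm{p.v.}\!\int_{-\beta}^1\frac{P(y)}y\,dy=\frac1k\Big(\log\frac1\beta+\frac5{12\beta}-\frac14-\frac{3\beta}4-\frac{\beta^2}{12}\Big).
$$
This decreases strictly from $+\infty$ to $-2/(3k)$ on $(0,1]$. It thus vanishes at a point $\beta_0<1$ which does not depend on $k$. Fix $k$ so large that $\cos(\pi/k)>\beta_0^{1/k}$.

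For $(\beta,x)=(\beta_0,0)$ all $2k$ inner and outer saddles are passes. By Lemma~\ref{lem:stab}(ii), for nearby parameters the passes are the lowest among them. At $\beta=\beta_0$, the value at the saddle near $\sigma$ changes by $-\langle x,\sigma\rangle+\Boh(|x|^2)$, and
$$
\max_{\sigma\text{ outer}}\langle x,\sigma\rangle\ge|x|\cos\frac\pi k>|x|\beta_0^{1/k}\ge\max_{\sigma\text{ inner}}\langle x,\sigma\rangle .
$$
So on a small circle $|x|=\delta$ all passes are outer. This remains true for $\beta$ slightly less than $\beta_0$, and then all passes at $x=0$ are inner. Fix such a $\beta$.

Now let
$$
h(w)=rw\,P(r^k/w^k),\qquad r\to0 .
$$
Since $h/r\to w$, this defines a polynomial curve for small $r$. We have $h(s/r)\to s$ and $h^\#(s/r)=r^2P(s^k)/s$. Hence $r^{-2}S(s)\to P(s^k)/s$ locally uniformly in $\C\setminus\{0\}$. For $z=r^2x$ it follows that $r^{-2}L_z\to L^{\beta,x}$, up to an additive constant.

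By Lemma~\ref{lem:stab}, for small $r$ every pass of a point with $|z|\le\delta r^2$ is inner or outer. The passes are inner near $z=0$ and outer on $|z|=\delta r^2$. The pass depends continuously on $z\notin\Sigma_*$. So $\Sigma_*$ separates the points near $0$ from this circle, and $\C\setminus\Sigma_*$ is disconnected.

It remains to find a wide cut-off. By symmetry $V$ is a polynomial in $s^k$, and its coefficients are $\Boh(r^2)$. By Lemma~\ref{lem:smallcut}, $D=\overline\D$ is a cut-off and $L_z\to0$ locally uniformly. For every $z\in\Omega$, the $3k$ solutions of $h(w)=z$ satisfy $\prod|w_j|=r^{3k}/(2\beta)$. So one of them has modulus at least $cr$, and the corresponding saddle is bounded as $r\to0$. By \eqref{path}, $\max B\to0$. Hence $D$ is wide for small $r$, which proves (ii). \qed

\end{document}
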